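\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\PP{\mathbb P}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\p{\mathfrak p}
\def\O{\mathcal O}\def\cC{\mathcal C}\def\cP{\mathcal P}\def\cS{\mathcal S}
\def\eps{\varepsilon}\def\vac{\mathbf 1}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title{Prym--Tyurin varieties and exceptional integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
The Schottky problem is solved for the Prym--Tyurin varieties of Weyl group
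coverings of the projective line. It is proved that a principally polarized
abelian variety is such a variety, of type $A$, $D$ or $E$, if and only if its
theta function satisfies the lowest Kac--Wakimoto equations along a Zariski
dense lattice. In types $D$ and $E$ it is shown that difference equations alone
suffice. In types $E_6$, $E_7$ and $E_8$ these describe $27$ five-secant,
$63$ six-secant and $135$ eight-secant planes of the Kummer variety.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent\textbf{0.1}
Soliton theory recognizes a Jacobian in two ways. The first uses a whole
hierarchy: the finite-dimensional orbits of the KP flows are Jacobians \cite{M}.
The second asks only for a finite condition on the theta function. This
condition is the KP equation in Shiota's proof of the Novikov conjecture
\cite{Sh}, and a trisecant of the Kummer variety in Krichever's proof of the
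Welters conjecture \cite{Kr1}.

Li and Mulase \cite{LM} extended the first kind of characterization to Prym
varieties of coverings of any degree. The second kind was extended to Prym
varieties of double coverings by Krichever \cite{Kr2}, and by Grushevsky and
Krichever \cite{GK}, who used a pair of quadrisecant planes. The introduction of
\cite{GK} asks whether Prym--Tyurin varieties of higher order have a similar
characterization.

\medskip\noindent\textbf{0.2}
The basic examples of such varieties are due to Kanev \cite{K1}, \cite{K2}.
Let $\Phi$ be an irreducible simply laced root system of rank $r\ge2$, with root
lattice $Q$ and Weyl group $W$. A $W$-covering of $\PP^1$ whose local monodromies
are reflections determines a principally polarized abelian variety. Type $A$
gives Jacobians, and type $D$ gives classical Prym varieties. Type $E_6$ gives
Prym--Tyurin varieties of exponent $6$, built from coverings of degree $27$, and
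the general principally polarized abelian sixfold is one of them \cite{ADFIO}.
We also allow certain collisions of branch points, and we call the resulting
varieties \emph{Prym--Tyurin varieties of type $\Phi$}
(Definition~\ref{def:PT}). This paper answers the question of \cite{GK} for them.

Put $\h=Q\otimes\C$, and normalize the inner product so that $(\alpha,\alpha)=2$
for roots. Fix a bimultiplicative function $\eps:Q\times Q\to\{\pm1\}$ with
$\eps(\beta,\beta)=(-1)^{(\beta,\beta)/2}$. Consider the following equations for
functions $\tau_\beta(x)$, where $\beta\in Q$ and $x\in\h$:
\begin{align}
\tau_0\tau_\lambda&=\tfrac12\sum_{\alpha+\beta=\lambda}
 \eps(\alpha,\beta)\,\tau_\alpha\tau_\beta,\label{M}\\
\tau_0\,\partial_h\tau_\alpha-\tau_\alpha\,\partial_h\tau_0
 &=\tfrac12\sum_{\beta+\gamma=\alpha}\eps(\beta,\gamma)(\beta,h)\,
 \tau_\beta\tau_\gamma,\label{N}\\
\tau_0\,\partial_h\partial_k\tau_0-\partial_h\tau_0\,\partial_k\tau_0
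 &=-\tfrac12\sum_{\alpha}(\alpha,h)(\alpha,k)\,\tau_\alpha\tau_{-\alpha}.\label{T}
\end{align}
All summation indices are roots, and pairs are ordered. In \eqref{M},
$\lambda\in Q$ and $(\lambda,\lambda)=4$. In \eqref{N}, $\alpha\in\Phi$ and
$h\perp\alpha$. In \eqref{T}, $h,k\in\h$ are arbitrary. These are the lowest
equations of the homogeneous hierarchy of Kac and Wakimoto \cite{KW}.

Let $A=\C^g/\Lambda$, $g\ge1$, be principally polarized, with theta function
$\theta$ and theta divisor $\Theta$. Take a homomorphism $a:Q\to\C^g$, a linear map
$U:\h\to\C^g$, and a polynomial $q$ of degree at most two on $\h\times\h$. Set
\begin{equation}\label{ansatz}
\tau_\beta(z,x)=e^{q(\beta,x)}\,\theta\big(z+a(\beta)+U(x)\big),\qquad z\in\C^g.
\end{equation}
We call $a$ \emph{dense} if the image of $a(Q)$ in $A$ is Zariski dense. For simple
$A$ this only means that the image is infinite. We shall prove (see
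Theorems~\ref{thm:direct} and \ref{thm:inverse} below)

\begin{thm}\label{A}
A principally polarized abelian variety is a Prym--Tyurin variety of type $\Phi$
if and only if there are $a$, $U$ and $q$, with $a$ dense, such that the functions
\eqref{ansatz} satisfy \eqref{M}, \eqref{N} and \eqref{T} for all $z$.
\end{thm}

\medskip\noindent\textbf{0.3}
Theorem~\ref{A} is an analogue of the Novikov conjecture. Outside type $A$ there is
also an analogue of the Welters conjecture, which contains no derivatives (see
Theorem~\ref{thm:secant} below).

\begin{thm}\label{B}
Let $\Phi$ be of type $D_n$ $(n\ge4)$, $E_6$, $E_7$ or $E_8$, and let $(A,\Theta)$ be
indecomposable. Suppose that $a$ is dense, and that $a(\alpha)\notin\Lambda$ for
every root $\alpha$. If, for some polynomial $q$ of degree at most two, the functions
$\tau_\beta=e^{q(\beta)}\theta(z+a(\beta))$ satisfy \eqref{M}, then $(A,\Theta)$ is a
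Prym--Tyurin variety of type $\Phi$.

Conversely, such $a$ and $q$ exist on the Prym--Tyurin variety of every simply
branched covering.
\end{thm}

Let $K:\C^g\to\C^{2^g}$ be the vector of second order theta functions, which defines
the Kummer map. The addition formula says that $\theta(z+s)\theta(z-s)=K(z)\cdot K(s)$.
Hence \eqref{M} is a linear relation among the vectors $K(a(\lambda')/2)$, where
$\pm\lambda'$ runs over the vectors of norm $4$ in $\lambda+2Q$. We obtain the
following configurations.
\[
\begin{array}{c|cccc}
\Phi&D_4&E_6&E_7&E_8\\\hline
\text{number of relations}&3&27&63&135\\
\text{points in each relation}&4&5&6&8
\end{array}
\]
Together with the main theorem of \cite{ADFIO}, Theorem~\ref{B} gives

\begin{cor}
The Kummer variety of a general principally polarized abelian sixfold has $27$
quintuples of distinct points, indexed by the lines on a cubic surface, each of
which lies in a $3$-plane.
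\end{cor}

\begin{rem}
The coefficients of the secant relations in Theorem~\ref{B} are required to come
from one quadratic function $q$. We do not know whether arbitrary nonzero
coefficients suffice in type $E$. In types $A$ and $D$ our theorems concern
curves carrying a pencil of given degree, so they do not replace those of
\cite{Sh}, \cite{Kr1} and \cite{GK}.
\end{rem}

\medskip\noindent\textbf{0.4}
We follow \cite{LM} in working modulo the negative half of a Heisenberg algebra.
The comparison of higher flows with $H^1(A,\O_A)$ goes back to \cite{M} and
\cite{Sh}, and the passage from a curve to a $\tau$-function goes back to
\cite{SW}. Spectral covers for general groups are developed in \cite{K2},
\cite{D} and \cite{BF}. Their polarizations are computed by abelianization in
\cite{LP}. The new points are that the lattice translations carry a solution
across the theta divisor, that the resulting covering recovers $A$ up to
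isomorphism and not only up to isogeny, and that \eqref{M} implies the other
equations. The last point rests on the fact that, outside type $A$, the root
polytope has only triangular two-dimensional faces.

\medskip\noindent\textbf{0.5}
Section~\ref{sec:PT} defines the Prym--Tyurin varieties. Section~\ref{sec:Gr}
shows that \eqref{M}--\eqref{T} determine a point of an affine Grassmannian.
The two directions of Theorem~\ref{A} are proved in Sections~\ref{sec:direct} and
\ref{sec:inverse}, and Theorem~\ref{B} is proved in Section~\ref{sec:secant}.

We work over $\C$. We write $G$ for the simply connected group of type $\Phi$,
$\g$ for its Lie algebra, and $T=\h/2\pi iQ$ for its maximal torus. The coordinate
on $\PP^1$ is $\zeta$, and we put $y=\zeta^{-1}$ and $\p=\zeta\h[\zeta]$.

\section{Weyl group coverings and Prym--Tyurin varieties}\label{sec:PT}

Let $\varpi:X\to\PP^1$ be a Galois covering with group $W$. The curve $X$ is smooth
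and projective, but it may be disconnected. Assume that $\infty$ is not a branch
point, and choose $o\in X$ above it. Put
\[
H=H^1(X,Q\otimes\R)^W\cong H^1(X,\h\otimes\O_X)^W,\qquad
E(u,u')=\frac1{|W|}\int_X(u\wedge u').
\]
The isomorphism is induced by the usual one for $\Jac(X)$. Thus $H$ is a complex
vector space and $E$ is a Riemann form. An element $p\in\p$, placed as a principal
part at $o$ and translated by $W$, defines a class $[p]\in H$. Since
$X\setminus\varpi^{-1}(\infty)$ is affine, every class is of this form.

Choose standard loops $\delta_1,\dots,\delta_m$ in $\C$ around the branch points
$b_j$, based near $\infty$, whose product is a large circle. Lifting them from the
sheet of $o$ gives monodromies $w_j\in W$, and points $o_j$ above $b_j$ fixed by
$w_j$.

\begin{Def}
A \emph{factorization} of the covering is a choice, for each $j$, of linearly
independent roots $\alpha_{j1},\dots,\alpha_{jk_j}$ such that
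$w_j=s_{\alpha_{j1}}\cdots s_{\alpha_{jk_j}}$. Let $L_j$ be the lattice that they
generate. The factorization is \emph{admissible} if $\sum_jL_j=Q$. The covering is
\emph{simply branched} if it has an admissible factorization with all $k_j=1$.
\end{Def}

Equivalently, a simply branched covering is a connected one whose local monodromies
are reflections. An admissible factorization describes a collision of simple branch
points, in which $k_j$ of them meet at $b_j$.

\begin{lem}\label{lem:tri}
For $u\in\h$ we have $(1-w_j)u\in L_j$ if and only if $(u,L_j)\subset\Z$. Moreover,
$(1-w_j)(Q\otimes\R)=L_j\otimes\R$.
\end{lem}

\begin{proof}
Drop the index $j$, and put $u_k=u$ and $u_{i-1}=s_{\alpha_i}u_i$. Then
$(1-w)u=\sum(\alpha_i,u_i)\alpha_i$. The numbers $(\alpha_i,u_i)$ are obtained from
the numbers $(\alpha_i,u)$ by an integral unitriangular matrix.
\end{proof}

Let $c$ be a cocycle of $\pi_1(\C\setminus\{b_j\})$ with values in $\h$. We call it
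\emph{integral} if $c(\delta_j)\in L_j$ for all $j$, and we call
$c(\delta_1\cdots\delta_m)$ its \emph{degree}. Since $w_j$ acts trivially on $Q/L_j$,
the degrees of integral cocycles fill out exactly $\sum_jL_j$. The space $H$ consists
of the classes of real cocycles of degree zero with $c(\delta_j)\in L_j\otimes\R$.
Let $H_\Z\subset H$ be the lattice of classes of integral cocycles of degree zero.

\begin{Def}\label{def:PT}
A \emph{Prym--Tyurin variety of type $\Phi$} is the polarized torus $(H/H_\Z,E)$ of a
$W$-covering with an admissible factorization.
\end{Def}

\begin{prop}\label{prop:unimod}
For an admissible factorization, $E$ is unimodular on $H_\Z$, and
$\dim_\C H=\frac12\sum k_j-r$.
\end{prop}

\begin{proof}
Inside a small disc, split $b_j$ into $k_j$ simple branch points. The unitriangular
change of variables above identifies the integral cocycles of the two coverings.
On each disc these cocycles are real coboundaries, so $E$ can be computed outside the
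discs, and it is unchanged. We may therefore assume simple branching.

Let $\mathbf Q$ and $\mathbf P$ be the direct images on $\PP^1$ of the local systems
with fibres $Q$ and the weight lattice $Q^*$. Since $r\ge2$, we have
$(1-s_\alpha)Q=(1-s_\alpha)Q^*=\Z\alpha$, and $\alpha$ is primitive in both lattices.
By the first fact, both $H^1(\PP^1,\mathbf Q)$ and $H^1(\PP^1,\mathbf P)$ have image
$H_\Z$ in $H$. By the second, the local coinvariants are torsion-free, so these two
groups are Poincar\'e dual modulo torsion. The dimension follows by counting cocycles
and coboundaries.
\end{proof}

\begin{rem}
For a simply branched covering this is Kanev's variety. In type $E_6$, for instance,
pairing with the $27$ minuscule weights maps $Q$ to $\Z^{27}$ and multiplies the form
by $6$. It therefore maps $H_\Z$ into the lattice of Kanev's variety and multiplies
$E$ by $6$. The induced polarization of that variety is six times a principal one
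\cite{K1}, so the two lattices agree.
\end{rem}

For any factorization, put $Z_j=\{t\in T\mid\alpha(t)=1\text{ for all }\alpha\in L_j\}$.
Let $\cS$ be the group of $W$-equivariant holomorphic maps
$\sigma:X\setminus\varpi^{-1}(\infty)\to T$ with $\sigma(o_j)\in Z_j$ for all $j$.

\begin{lem}\label{lem:sigma}
For $\sigma\in\cS$, the monodromy of $(2\pi i)^{-1}\log\sigma$ is an integral cocycle
$c$. Every integral cocycle arises from some $\sigma\in\cS$ which near $o$ has the form
\begin{equation}\label{sigma}
\sigma=\zeta^\beta\exp(p)\,k,\qquad \beta\in Q,\quad p\in\p,
\end{equation}
where $k$ is $T$-valued and holomorphic at $o$. For $\sigma$ of this form, $c$ has
degree $\beta$. If $\beta=0$, the class of $c$ in $H$ is $\pm[p]$, with a universal sign.
\end{lem}

\begin{proof}
A branch $F$ of $(2\pi i)^{-1}\log\sigma$ extends to $o_j$, and
$c(\delta_j)=(1-w_j)F(o_j)$. By Lemma~\ref{lem:tri}, this lies in $L_j$ exactly when
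$\sigma(o_j)\in Z_j$. Conversely, on the affine curve $X\setminus\varpi^{-1}(\infty)$,
the class of an integral cocycle is represented by an equivariant algebraic
$\h$-valued form. A suitable primitive $F$ of this form has monodromy $c$, and we take
$\sigma=\exp(2\pi iF)$. If $\beta=0$, then $d\log\sigma$ is a differential of the
second kind with periods $2\pi ic$ and principal part $dp$. This gives the last
assertion.
\end{proof}

\section{The Heisenberg flows on the affine Grassmannian}\label{sec:Gr}

Let $F=\C[Q]\otimes\Sym(y\h[y])$ be the basic representation of the affine algebra of
$\g$ in the Frenkel--Kac realization \cite{FK}, completed with respect to degree.
Write $\xi_n$ for the action of $\xi\zeta^n$. The vacuum $\vac=e^0$ is killed by
$\g[\zeta]$. The part of degree one is $\g$, with root vectors $E_\alpha=e^\alpha$.
The modes $E_{\alpha,n}$ are given by
\begin{equation}\label{vertex}
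\sum_nE_{\alpha,n}t^{-n-1}\,e^\beta=\eps(\alpha,\beta)\,t^{(\alpha,\beta)}
\exp\Big(\sum_{n>0}\frac{\alpha_{-n}t^n}n\Big)e^{\alpha+\beta}.
\end{equation}
Let $\cC\subset F$ be the orbit of $\C^*\vac$ under the loop group $G((y))$, with its
usual scheme structure \cite{Kas}. Let $G_1\subset G[[y]]$ and $T_1\subset T[[y]]$ be
the kernels of evaluation at $y=0$. We use the following standard facts.

\begin{enumerate}
\item[(F1)] The Grassmannian $\cC/\C^*=G((y))/G[\zeta]$ parametrizes $G$-bundles $\cP$
on $\PP^1$ with a formal trivialization at $\infty$. The stabilizer of a point in
$\g((y))$ is the space of algebraic sections of $\ad\cP$ over $\C$.
\item[(F2)] The \emph{big cell} is the open set on which the coefficient of $\vac$ is
invertible. It is dense, and $\C^*\times G_1$ acts on it simply transitively.
\item[(F3)] The shift $S_\beta:e^\gamma\mapsto e^{\gamma-\beta}$ commutes with $h_n$ for
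$h\in\h$ and $n\ne0$. It lifts an element of $\zeta^\beta T$ \cite{FK}. The shifts of
the big cell cover $\cC$.
\item[(F4)] The canonical section of $\det R\Gamma(\PP^1,\ad\cP(-1))^{-1}$ has divisor
$2h_\Phi$ times that of the coefficient of $\vac$. Here $h_\Phi$ is the Coxeter number
\cite{KNR}, \cite{LS}.
\end{enumerate}

For $s=(\beta,x)$, with $x$ a formal point of $\h$, put $S_s=S_\beta\exp(x\zeta)$.
For $v\in F$, let $\tau_s(v)=\tau_\beta(v)(x)$ be the coefficient of $\vac$ in $S_sv$.
For $p\in\p$ and $K\in y\h[[y]]$, let $\langle p,K\rangle$ be the scalar commutator of
$p$ and $K$ on $F$. For $t\in T$ we then have
\begin{equation}\label{gauge}
\tau_s(t\exp(K)v)=\beta(t)\,e^{\langle x\zeta,K\rangle}\,\tau_s(v).
\end{equation}
Equations \eqref{M}--\eqref{T} are invariant under multiplication of $\tau_s$ by a
constant times a character of $s$. We say that they hold \emph{at $\beta$} if they hold
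for the family $\gamma\mapsto\tau_{\beta+\gamma}$. If the functions \eqref{ansatz}
satisfy them for all $z$, then they satisfy them at every $\beta$, because $q$ is
quadratic.

For $\xi\in\g$, let $\omega(\xi)$ be the class of $\frac12\xi_{-1}^2\vac$ modulo
$\g_{-2}\vac$. The map $\omega$ is $G$-equivariant. The space $\g_{-2}\vac$ is spanned
by the vectors $h_{-2}\vac$ and $\alpha_{-1}e^\alpha$. For
$\xi=u+\sum u_\alpha E_\alpha$ with $u\in\h$, formula \eqref{vertex} gives
\begin{equation}\label{omega}
\begin{aligned}
\omega(\xi)={}&\tfrac12\sum_{(\alpha,\beta)=0}\eps(\alpha,\beta)u_\alpha u_\beta\,
 e^{\alpha+\beta}
 +\tfrac12\Big(u_{-1}^2-\tfrac12\sum_\alpha u_\alpha u_{-\alpha}\alpha_{-1}^2\Big)\vac\\
&+\sum_\alpha\Big(u_\alpha u+\tfrac12\sum_{\beta+\gamma=\alpha}
 \eps(\beta,\gamma)u_\beta u_\gamma\,\beta\Big)_{-1}e^\alpha .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:eq}
For $v\in\cC$, the functions $\tau_\beta(v)$ satisfy \eqref{M}--\eqref{T} at every
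$\beta$.
\end{lem}

\begin{proof}
By (F2) and (F3), it is enough to treat $\beta=0$, $x=0$ and
$v=\exp(\xi y+\xi'y^2+\cdots)\vac$. The degree one part of $v$ is $\xi$, and the degree
two part is $\omega(\xi)$ modulo $\g_{-2}\vac$. The three sums of components in
\eqref{omega} give \eqref{M}, \eqref{T} and \eqref{N}, in this order.
\end{proof}

\begin{prop}\label{prop:finite}
Let $R$ be a commutative $\C$-algebra.
\begin{enumerate}
\item Suppose that $\tau_0\in R[[x]]^*$ and $\tau_\alpha\in R[[x]]$, $\alpha\in\Phi$,
satisfy \eqref{N} and \eqref{T}. Then they are the functions $\tau_0(v)$ and
$\tau_\alpha(v)$ of some $v\in\cC(R)$. This $v$ is unique up to $\exp(K)$ with
$K\in y^2(\h\otimes R)[[y]]$.
\item Suppose that $R$ is a domain. Consider two families $(\tau_\beta)_{\beta\in Q}$
in $R[[x]]$ that satisfy \eqref{M}--\eqref{T} at every $\beta$ and agree on
$\Phi\cup\{0\}$. If one of them has no zero member, then they are equal.
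\end{enumerate}
\end{prop}

\begin{proof}
(1) For $v$ in the big cell, write $\exp(x\zeta)v=\tau_0(x)\psi(x)\vac$ with
$\psi\in G_1$. Differentiation gives
\begin{equation}\label{dress}
\partial_h\psi=h\zeta\,\psi-\psi\,(\psi^{-1}h\zeta\,\psi)_{\ge0}
=h\zeta\,\psi-\psi\,(h\zeta+[h,u]),
\end{equation}
where $u=\sum(\tau_\alpha/\tau_0)E_\alpha$.

Now start from the given functions. Fix a regular $h\in\h$, and restrict them to the
line $\C h$. Equation \eqref{dress} says that $\psi$ conjugates
$\partial_h-h\zeta-[h,u]$ to $\partial_h-h\zeta$. Since $\ad h$ is invertible on the
sum of the root spaces, this equation can be solved order by order in $y$. The solution
is unique up to a constant left factor in $T_1$. This is the formal diagonalization of
\cite{DS}.

Put $v=\psi(0)\vac$. The first form of \eqref{dress} is an evolution equation, so $v$
has the given ratios $\tau_\alpha/\tau_0$ on the line. Equation \eqref{N} expresses
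every derivative of $\tau_\alpha/\tau_0$ through its derivative along $h$ and through
products of such ratios. Hence the ratios agree everywhere. By \eqref{T}, the two
functions $\tau_0$ then differ by a unit of $R$ times the exponential of a linear form.
By \eqref{gauge}, this discrepancy is removed by a unique choice of a scalar and of the
first coefficient of the factor in $T_1$.

(2) By translation and induction, it is enough to prove agreement at $\alpha+\gamma$
for $\alpha,\gamma\in\Phi$. First, \eqref{M} determines $\tau_\lambda$ for all
$\lambda$ of norm $4$. Next let $(\alpha,\gamma)=1$. Apply \eqref{N} at $\gamma$, with
the root $\alpha-\gamma$ and $h=\alpha+\gamma$. It contains
$\tau_0\tau_{\alpha+\gamma}$ with coefficient $\pm3$, and all its other indices have
norm $2$ or $4$. Finally, \eqref{T} at $\alpha$, with $h=k=\alpha$, determines
$\tau_0\tau_{2\alpha}$.
\end{proof}

\section{Linear families and their theta functions}\label{sec:direct}

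We write $D_V$ for the derivative along $V\in\C^g$.

\begin{Def}
A \emph{linear family} on a complex torus $A=\C^g/\Lambda$ is a holomorphic map
$v:\C^g\to\cC$ with the following properties.
\begin{enumerate}
\item For $m\in\Lambda$ we have $v(z+m)=\chi_m(z)k_mv(z)$. Here $\chi_m$ is a scalar
function, and $m\mapsto k_m\in T[[y]]$ is a homomorphism modulo the centre of $G$.
\item There is a linear map $P:\C^g\to\h((y))$ such that $D_Vv-P(V)v$ is a scalar
multiple of $v$.
\item Some $\xi\in\h((y))$, with a pole whose leading coefficient is regular,
stabilizes every line $\C v(z)$.
\end{enumerate}
\end{Def}

Let $\cP_z$ be the bundle of $v(z)$. By (F1), $\xi$ is the expansion of a section
$\varphi$ of $\ad\cP_z$ over $\C$. Thus the invariant polynomials of $\xi$ are
polynomials in $\zeta$, and they define a map $\C\to\h/W$. Pull back $\h\to\h/W$, then
normalize and complete. This gives a $W$-covering $X$ that does not depend on $z$. It is
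unramified over $\infty$, and the branch $\xi$ marks a point $o$.

An automorphism of $\cP_z$ over $\C$ that fixes $\varphi$ defines an equivariant map
$X\setminus\varpi^{-1}(\infty)\to T$. Indeed, the map is defined wherever $\varphi$ is
regular semisimple. It extends to the remaining points because the eigenvalues of the
automorphism and of its inverse are bounded there. Let $p(V)\in\p$ be the principal part
of $P(V)$, and put $j(V)=[p(V)]\in H$.

\begin{prop}\label{prop:family}
Let $v$ be a linear family.
\begin{enumerate}
\item Suppose that $S_\beta v(z)\in\C^*\,T[[y]]\,v(z+z')$. Then $(\cP_z,\varphi)$ has a
holomorphic automorphism over $\C$ which near $o$ is $\zeta^{-\beta}\exp(p(z'))k$, with
$k$ holomorphic at $o$.
\item If the coefficient of $\vac$ in $v(z)$ is not identically zero, then its divisor
on $A$ has class $j^*E$.
\end{enumerate}
\end{prop}

\begin{proof}
By property (2), the connection $d-P(dz)$ along $\C^g$, written in the formal
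trivialization, extends to a holomorphic connection on $\cP|_{\C\times\C^g}$. It is flat,
and $\varphi$ is parallel.

Near $\infty$ there are convergent trivializations in which $\varphi=\xi$. They differ
from the formal one by elements of $T[[y]]$. In such a trivialization, the connection is
$d-p(dz)$ plus an $\h$-valued term that is holomorphic at $\infty$. So parallel transport
from $z$ to $z+z'$ is $\exp(p(z'))$ times a factor holomorphic at $\infty$. Compose it
with the isomorphism over $\C$ given by the hypothesis. This proves (1).

For (2), note that $\ad\cP$ descends to $\PP^1\times A$. On $X\times A$, the section
$\varphi$ and a choice of Borel subalgebra containing $\h$ define a filtration of
$\varpi^*\ad\cP$. This is a filtration by subbundles: over $\C$ it is parallel, and near
$\infty$ it is visible in the above trivializations. Its quotients are line bundles
$\mathcal N_\mu$, where $\mu$ runs over the weights of $\g$ with multiplicity.

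The fibre of $\ad\cP$ at $\infty$ is $\g$ twisted by the constants $k_m(0)$. Hence every
$\mathcal N_\mu$ is numerically trivial in the direction of $A$. In the direction of $X$,
its class in the Picard group moves linearly in $z$, with derivative $\pm(\mu,j)$. Let
$\theta_X$ be the canonical polarization of $\Jac(X)$. By Grothendieck--Riemann--Roch,
\[
-c_1\big(R\Gamma(\ad\cP(-1))\big)
=-\frac1{|W|}\sum_\mu\int_X\frac{c_1(\mathcal N_\mu)^2}2
=\frac1{|W|}\sum_{\alpha\in\Phi}(\alpha,j)^*\theta_X=2h_\Phi\,j^*E.
\]
The last equality uses $\sum_\alpha(\alpha,h)(\alpha,k)=2h_\Phi(h,k)$. Now apply (F4).
\end{proof}

\begin{thm}\label{thm:direct}
On every Prym--Tyurin variety of type $\Phi$ there are $a$, $U$ and $q$, with $a$ dense,
such that \eqref{ansatz} satisfies \eqref{M}--\eqref{T}. For a simply branched covering
we can also arrange that $a(\alpha)\notin\Lambda$ for all roots $\alpha$.
\end{thm}

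\begin{proof} The proof has three parts.

\smallskip\noindent(I) \textsl{Construction of a linear family.}
Let $G_j\supset T$ be the connected reductive subgroup of $G$ with roots $\Phi\cap L_j$.
Its centre is $Z_j$. Lift $w_j$ to an element $n_j$ of the normalizer of $T$ in the
compact form of $G_j$. After multiplying the last lift by an element of $T$, we may
assume that $n_1\cdots n_m=1$. Thus we have a flat $G$-bundle on $\PP^1\setminus\{b_j\}$,
trivialized near $\infty$, on which $\cS$ acts away from $\infty$.

Write $n_j=\exp(2\pi i\lambda_j)$, where $\lambda_j$ is conjugate in $G_j$ to a point of
the fundamental alcove. The eigenvalues of $\ad\lambda_j$ on $\operatorname{Lie}G_j$ then
lie in $[-1,1]$. Extend the bundle across $b_j$ by the frame $t^{\lambda_j}$, where
$t=\zeta-b_j$, and call the result $\cP$.

The action of $\cS$ extends across $b_j$. To see this, write $\sigma=\sigma(o_j)\exp\eta$
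near $o_j$. The first factor is central in $G_j$. We have $\eta=O(|t|^c)$ for some $c>0$.
So in the new frame $\eta$ is single-valued and $O(|t|^{c-1})$, hence holomorphic. For the
same reason, equivariant $\h$-valued functions on $X\setminus\varpi^{-1}(\infty)$ are
sections of $\ad\cP$.

Identify $H$ with $\C^g$ and $H_\Z$ with $\Lambda$. Choose a linear section $p:H\to\p$ of
the map $[\ ]$. Reglue $\cP$ at $\infty$ by $\exp p(z)$, and lift the resulting family to a
holomorphic map $v:\C^g\to\cC$. Property (2) of a linear family is clear.

An element of $\p$ with class zero is the principal part of an equivariant function that
is regular away from $\infty$. These elements have finite codimension in $\p$, so one of
them has a regular leading coefficient. This gives property (3), and the associated
covering is $X$. Multiplying by exponentials of such functions, we may also assume that
the principal part in \eqref{sigma} lies in $p(H)$.

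Now apply Lemma~\ref{lem:sigma} to a basis of $H_\Z$. This gives property (1). Apply it
also to integral cocycles whose degrees form a basis of $Q$; these exist by admissibility.
Put $U(x)=[x\zeta]$. We obtain
\begin{equation}\label{shift}
S_sv(z)=\chi_s(z)\,k_s\,v(z+z_s),\qquad z_s=a(\beta)+U(x),
\end{equation}
where $a:Q\to\C^g$ is a homomorphism, and $k_s\in T[[y]]$ is independent of $z$ and
multiplicative in $s$ modulo the centre of $G$.

\smallskip\noindent(II) \textsl{The $\tau$-functions.}
By \eqref{shift} and (F3), the coefficient of $\vac$ in $v(z)$ is not identically zero.
By Propositions~\ref{prop:family} and \ref{prop:unimod}, its divisor is a theta divisor.
After translating $z$ and rescaling $v$, we may assume that this coefficient is
$\theta(z)$.

The operators $S_s$, $k_s$ and $k_m$ commute up to constant scalars. Comparing
\eqref{shift} at $z$ and at $z+m$, we find that $\chi_s(z+m)/\chi_s(z)$ is constant. Hence
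$\chi_s(z)=f(s)e^{l_s(z)}$ with $l_s$ linear in $z$. Composing two relations
\eqref{shift} shows that $l_s$ is additive in $s$, and that $f(s+s')/f(s)f(s')$ is
bimultiplicative. So $f=e^q$ with $q$ of degree at most two, and
\[
\tau_s(v(z))=e^{l_s(z)}e^{q(s)}\theta(z+z_s).
\]
The first factor is a character of $s$. The equations now follow from Lemma~\ref{lem:eq}.

\smallskip\noindent(III) \textsl{Density.}
Changing the coordinate $\zeta$ lets $o$ move in its component of $X$, and does not change
$A$. Consider the finite homomorphism $A\to\Jac(X)\otimes Q$. By \eqref{sigma}, it sends
$a(\beta)$ to $\pm\sum_ww(\beta)\otimes[w(o)]$. The derivative of this point with respect
to $o$ is a nonzero multiple of $U(\beta)$. The pairing of $U(\beta)$ with an equivariant
holomorphic form $\eta$ is a nonzero multiple of $(\beta,\eta(o))$. Hence these derivatives
span $H$ as $o$ and $\beta$ vary.

The variety $A$ has only countably many algebraic subgroups. So $a$ is dense for very
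general $o$. If the covering is simply branched, then $X$ is connected and $\h$ is an
irreducible $W$-module. Therefore $(\alpha,\eta)$ is not identically zero when $\eta\neq0$,
and $a(\alpha)$ moves with $o$.
\end{proof}

\section{The inverse construction}\label{sec:inverse}

\begin{thm}\label{thm:inverse}
If $a$ is dense and \eqref{ansatz} satisfies \eqref{M}--\eqref{T}, then $(A,\Theta)$ is a
Prym--Tyurin variety of type $\Phi$.
\end{thm}

Write $\theta(z+m)=e^{\ell_m(z)}\theta(z)$ for $m\in\Lambda$, and let $\ell'_m$ be the linear
part of the affine function $\ell_m$. Recall that $H^1(A,\O_A)=H^1(\Lambda,\O(\C^g))$.
Sending $V$ to the cocycle $m\mapsto\ell'_m(V)$ defines an isomorphism
\begin{equation}\label{H1}
\C^g\overset{\sim}{\longrightarrow}H^1(A,\O_A).
\end{equation}
As before, we write $s=(\beta,x)$ and $z_s=a(\beta)+U(x)$.

\begin{proof} We construct a linear family in (I)--(III), and identify its covering in
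(IV) and (V).

\smallskip\noindent(I) \textsl{Construction of $v(z)$.}
By density, the open sets $\{z\mid\theta(z+a(\beta))\ne0\}$ cover $\C^g$. On each of them,
apply Proposition~\ref{prop:finite} at $\beta$, with $R$ the ring of holomorphic functions.
We obtain holomorphic maps to $\cC$ whose $\tau$-functions are all the given ones. On
overlaps, these maps differ by unique factors $\exp K(z)$ with $K\in y^2\h[[y]]$. Since
$H^1(\C^g,\O)=0$, we can glue them to a single holomorphic map $v:\C^g\to\cC$ with
$\tau_s(v(z))=\tau_s(z)$. Note that $v$ is defined along $\Theta$ as well.

The uniqueness statement in Proposition~\ref{prop:finite}, together with \eqref{gauge},
has the following consequence.

\smallskip
$(*)$ Suppose that the $\tau$-functions of a second holomorphic family in $\cC$ are those
of $v$, multiplied by $c$ times a character of $s$ that does not depend on $z$. Then that
family is $c\,t\exp(K(z))v(z)$. Here $t\in T$, and $K(z)\in y\h[[y]]$ is unique, holomorphic,
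and has a constant first coefficient. The same holds with formal parameters.

\smallskip
In particular,
\begin{equation}\label{period}
v(z+m)=e^{\ell_m(z)}\,t_m\exp(K_m(z))\,v(z),
\end{equation}
and each coefficient of $K_m$ is a cocycle of $\Lambda$. By \eqref{H1}, we can multiply
$v$ by a further factor $\exp K(z)$, with $K\in y^2\h[[y]]$, so that all $K_m$ are constant and
\begin{equation}\label{nu}
\langle p,K_m\rangle=\ell'_m(\nu(p))\qquad(p\in\p)
\end{equation}
for a linear map $\nu:\p\to\C^g$. For $p=h\zeta$, this relation holds already, with
$\nu(p)=U(h)$.

Since $q$ is quadratic, $(*)$ also gives
\begin{equation}\label{shift2}
S_sv(z)=c_s\,t_s\exp(K_s(z))\,v(z+z_s),
\end{equation}
with $c_s$ and $t_s$ independent of $z$. Comparison with \eqref{period} shows that $K_s(z)$
is periodic. Hence it is constant.

\smallskip\noindent(II) \textsl{Every flow is a translation.}
For $p\in\p$, put $v'=(p-D_{\nu(p)})v$. By \eqref{nu}, $v'$ obeys the same rule
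\eqref{period} as $v$. So $\tau_s(v'(z))$ is a section of the same translate of $\O(\Theta)$
as $\tau_s(z)$. The polarization is principal, and therefore
\[
\tau_s(v'(z))=c(s)\,\tau_s(z),
\]
with $c(s)$ independent of $z$. Applying $p-D_{\nu(p)}$ to \eqref{shift2} gives
$c(s+s')=c(s')+\langle p,K_s\rangle$. Thus $c$ is an affine function of $s$.

Apply $(*)$ over the dual numbers. It shows that $v'=(c(0)+K(z))v$ with
$K(z)\in\h[[y]]$. Again $K(z)$ is periodic, hence constant. We have proved that for every
$p\in\p$ there is a constant $K\in\h[[y]]$ such that
\begin{equation}\label{flow}
D_{\nu(p)}v\in(p-K+\C)\,v .
\end{equation}

The kernel of $\nu$ has finite codimension in $\p$. So it contains an element $p$ with
regular leading coefficient. Then $\xi=p-K$ stabilizes every line $\C v(z)$.

\smallskip\noindent(III) \textsl{Every translation is a flow.}
We show that $\nu$ is surjective. The argument is a form of Griffiths' criterion \cite{G}.
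Off $\Theta$, write $v=\theta\,\psi\vac$ with $\psi\in G_1$, and put
\[
\varphi(z)=\psi^{-1}\xi\psi\in\g[\zeta].
\]
This is meromorphic in $z$, and $\varphi(z+m)=\Ad(t_m)\varphi(z)$. So $\varphi$ is an
algebraic section over $A\setminus\Theta$ of a bundle with structure group $T$. By
\eqref{shift2}, the elements $\varphi(z)$ and $\varphi(z+a(\beta))$ are conjugate under
$G[\zeta]$ whenever both are defined.

Fix $b\in\C$ and $n\ge1$, and put $R=\C[\zeta]/(\zeta-b)^n$. Consider the points of
$A\setminus\Theta$ at which the image of $\varphi$ in $\g\otimes R$ lies in a given orbit of
$G(R)$. They form a Zariski locally closed set. If this set is nonempty, then it is dense,
because $a$ is dense. So only one orbit occurs.

Fix $z_0\notin\Theta$ and $V\in\C^g$. We conclude that at $z_0$ the derivative
$D_V\varphi$ lies in $[\varphi,\g[\zeta]]$ modulo every power of every maximal ideal of
$\C[\zeta]$. Hence $D_V\varphi=[\varphi,M]$ for some $M\in\g[\zeta]$. On the other hand,
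$D_V\varphi=[\varphi,\psi^{-1}D_V\psi]$. Therefore
$\eta=\psi(\psi^{-1}D_V\psi-M)\psi^{-1}$ commutes with $\xi$, and so lies in $\h((y))$.
It follows that $D_Vv(z_0)\in(\eta+\C)v(z_0)$.

Let $p$ be the principal part of $\eta$, and put $V'=V-\nu(p)$. By \eqref{flow},
\[
D_{V'}v(z_0)\in(\h[[y]]+\C)\,v(z_0).
\]
Put $f=D_{V'}\log\theta$. Then $f(z_0+a(\beta))$ is an affine function of $\beta$ wherever
it is defined. So the meromorphic function $f(z+z')+f(z-z')-2f(z)$ on $A\times A$ vanishes on
a Zariski dense set, and hence identically. Thus $f$ is affine, and the cocycle
$\ell'_m(V')=f(z+m)-f(z)$ is a coboundary. By \eqref{H1}, $V'=0$.

Choose a linear section of $\nu$. By \eqref{period} and \eqref{flow}, $v$ is a linear family.
Let $X$ be its covering, and let $j:\C^g\to H$ be the associated map. If $\nu(p)=0$, then
$p-K$ is a section of $\ad\cP_z$ over $\C$ that commutes with $\varphi$. It defines an
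equivariant function on $X$ with principal part $p$, so $[p]=0$. Hence $j(\nu(p))=[p]$ for
all $p$, and $j$ is surjective.

\smallskip\noindent(IV) \textsl{Construction of a factorization.}
Fix $z$. Let $\Gamma_i\subset T$ be the group of values at $o_i$ of the germs at $b_i$ of
automorphisms of $(\cP_z,\varphi)$. Let $\Phi_i$ be the set of roots that are trivial on
$\Gamma_i$. We claim that $w_i$ lies in the Weyl group of $\Phi_i$.

Trivialize $\cP_z$ over $\O=\C[[\zeta-b_i]]$. Over a finite extension of the fraction field,
identify the centralizer of $\varphi$ with $T$ by means of $o_i$. Let $\sigma\in G(\O)$ fix
$\varphi$. In a faithful representation, Hensel's lemma decomposes the underlying
$\O$-module according to the eigenvalues of $\sigma$ at the closed point. The constant element
$\sigma(o_i)\in T$ acts on each summand by the corresponding eigenvalue. So it also belongs to
$G(\O)$.

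In this way, the Zariski closure of $\Gamma_i$ becomes a diagonalizable subgroup scheme of $G$
over $\O$. By rigidity of such subgroups \cite[Exp.~IX]{SGA}, it is conjugate under $G(\O)$ to
a constant one. The identity component of its centralizer is therefore a split reductive
group. This group has root system $\Phi_i$, and the centralizer of $\varphi$ is a maximal torus
of its generic fibre. The monodromy of a maximal torus in a split connected reductive group
lies in the Weyl group of that group. This proves the claim.

Every element of a Weyl group is a product of reflections in linearly independent roots
\cite[Lemmas 2 and 3]{C}. Write each $w_i$ in this way, using roots of $\Phi_i$. For the
resulting factorization we have $\Gamma_i\subset Z_i$. Hence every holomorphic automorphism of
$(\cP_z,\varphi)$ over $\C$ defines an element of $\cS$.

\smallskip\noindent(V) \textsl{Identification of $A$.}
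Apply Proposition~\ref{prop:family}(1) to \eqref{shift2}, with $x=0$. By
Lemma~\ref{lem:sigma}, every element of $Q$ is the degree of an integral cocycle. So the
factorization is admissible. The same argument, applied to \eqref{period}, gives
$j(\Lambda)\subset H_\Z$.

By Proposition~\ref{prop:family}(2), the class of $\Theta$ is $j^*E$. This form is
nondegenerate, so $j$ is injective. Thus $j$ is an isomorphism of complex vector spaces.
Finally, $E$ is unimodular both on $j(\Lambda)$ and on $H_\Z$. Hence these lattices are equal,
and $j$ induces an isomorphism $(A,\Theta)\cong(H/H_\Z,E)$.
\end{proof}

\section{A characterization by multisecants}\label{sec:secant}

In this section $\Phi$ is of type $D_n$ $(n\ge4)$ or of type $E$. Join two points of $Q$ by an
\emph{edge} if their difference is a root. Call three mutually joined points a \emph{triangle}.
We need two facts.

First, the complex of edges and triangles is simply connected. Indeed, $Q$ is generated by the
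roots, subject to commutativity and to the relations given by triangles. A parallelogram spanned
by nonorthogonal roots consists of two triangles. A square spanned by orthogonal roots $\alpha$
and $\gamma$ is coned off by any root $\delta$ with $(\delta,\alpha)=(\delta,\gamma)=1$. Such a
root exists because $\Phi$ is irreducible.

Second, consider the convex hull of $\Phi$. Its edges are the pairs of roots with inner product
$1$. The highest root is a fundamental weight. By the usual description of the faces of an orbit
polytope, every two-dimensional face is therefore a triangle of linearly independent roots. This
is what fails in type $A_n$ for $n\ge3$. These triangles form a simply connected complex, and any
two edges of the polytope are connected by a chain of them.

Let $M$ be a complex vector space. A \emph{closed system} assigns to each oriented edge an element
\[
n_{\beta\beta'}=-n_{\beta'\beta}\in\big(\h/\C(\beta'-\beta)\big)\otimes M,
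\]
in such a way that the sum around each triangle vanishes modulo the plane of that triangle. A
\emph{primitive} of the system is a map $I:Q\to\h\otimes M$ with
$I_{\beta'}-I_\beta\equiv n_{\beta\beta'}$ on every edge.

\begin{lem}\label{lem:prim}
\begin{enumerate}
\item Every closed system has a primitive. It is unique up to adding a function
$\beta\mapsto u+\beta\otimes t$, with $u\in\h\otimes M$ and $t\in M$.
\item A closed system supported on the edges at one vertex has a primitive supported at that
vertex.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Lift the $n_{\beta\beta'}$ antisymmetrically to $\h\otimes M$. The lift on an edge $e$ can
be changed by $(\beta'-\beta)\otimes t_e$. The condition that the sum around a triangle be zero
prescribes the differences of the $t_e$ on its three edges, and nothing more.

Fix a vertex $\beta$. For roots with $(\alpha,\gamma)=1$, write the sum around the triangle
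$\beta,\beta+\alpha,\beta+\gamma$ as $\alpha\otimes\kappa(\alpha,\gamma)$ modulo $\alpha-\gamma$.
The difference prescribed between the two edges at $\beta$ is then $-\kappa(\alpha,\gamma)$.

Let $\alpha_1,\alpha_2,\alpha_3$ be a face of the root polytope. The three corresponding sums add
up to the sum around the triangle with vertices $\beta+\alpha_i$. That sum lies in the span of
the $\alpha_i-\alpha_k$, and this span does not contain $\alpha_1$. Hence
\[
\kappa(\alpha_1,\alpha_2)+\kappa(\alpha_2,\alpha_3)+\kappa(\alpha_3,\alpha_1)=0.
\]
By the second fact, there are values $t^\beta_e$, for the edges $e$ at $\beta$, that have all the
prescribed differences.

The differences $t_e^\beta-t_e^{\beta'}$, for $e=\beta\beta'$, add up to zero around every triangle.
By the first fact, we can add a constant to each $t^\beta$ so that these differences all vanish.
The corrected lifts then add up to zero around every triangle, so they have a primitive.

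For uniqueness, let $I_{\beta'}-I_\beta=(\beta'-\beta)\otimes t_e$ on every edge. Then $t_e$ is
constant on each triangle, and hence everywhere.

(2) We may assume that $M=\C$. The data are affine lines in $\h$, one in each root direction, and
two of them meet whenever their roots form an edge of the polytope. Three pairwise meeting lines
with independent directions are concurrent. By the second fact, all the lines pass through one
point.
\end{proof}

\begin{thm}\label{thm:secant}
Under the hypotheses of the first part of Theorem~\ref{B}, there are a linear map $U$ and an
extension of $q$ to $\h\times\h$ such that \eqref{ansatz} satisfies \eqref{M}, \eqref{N} and
\eqref{T}.
\end{thm}

Theorem~\ref{B} follows from this and from Theorems~\ref{thm:inverse} and \ref{thm:direct}.

\begin{proof} The proof has four parts.

\smallskip\noindent(I) \textsl{A closed system.}
For $h\perp\alpha$, let $N_{\beta,\beta+\alpha}(h)$ be the right-hand side of \eqref{N} at $\beta$.
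It is antisymmetric in the two vertices. We claim that if $(\alpha,\gamma)=1$ and
$h\perp\alpha,\gamma$, then
\begin{equation}\label{cubic}
\tau_\gamma N_{0,\alpha}(h)+\tau_0N_{\alpha,\gamma}(h)+\tau_\alpha N_{\gamma,0}(h)=0.
\end{equation}

In $N_{\alpha,\gamma}(h)$, the coefficient of $\tau_0\tau_{\alpha+\gamma}$ is zero. Every other term
is a product $\tau_\delta\tau_\lambda$, with $\delta\in\Phi$ and $\lambda$ of norm $4$. Substituting
\eqref{M} for $\tau_0\tau_\lambda$ turns the left side of \eqref{cubic} into a cubic polynomial in
the $\tau_\delta$, $\delta\in\Phi$. This polynomial vanishes on $\cC$, because there
\[
N_{\beta\beta'}(h)=\tau_\beta\tau_{\beta'}\,\partial_h\log(\tau_{\beta'}/\tau_\beta).
\]
The $\tau_\delta$ take arbitrary values on the big cell, so the polynomial is zero. This proves the
claim.

Thus $n_{\beta\beta'}=N_{\beta\beta'}/\tau_\beta\tau_{\beta'}$ is a closed system with values in the
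field $M$ of meromorphic functions on $A$. It satisfies
$n_{\beta,\beta+\alpha}(z)=n_{0,\alpha}(z+a(\beta))$. Let $I$ be a primitive.

\smallskip\noindent(II) \textsl{Construction of $U$.}
Let $\Theta_\beta$ be the divisor of $\tau_\beta$. It is irreducible, because $A$ is indecomposable.
For a prime divisor $D$, the set of $\beta$ with $\Theta_\beta=D$ contains no edge, because
$a(\alpha)\notin\Lambda$. The polar parts of $n$ along $D$ are simple, and they are supported on the
edges that meet this set. By Lemma~\ref{lem:prim}(2), they have a primitive $I^D$ that has simple
poles and is supported on this set.

Let $h\perp\beta$. By the uniqueness in Lemma~\ref{lem:prim}(1), the function $(I_\beta-I_0,h)$ has
polar part $(I^D_\beta-I^D_0,h)$ along $D$. So it has at most simple poles, and only along $\Theta$
and $\Theta_\beta$. Regard $\pi=I_0^\Theta$ as a rational section of $\h\otimes\O_\Theta(\Theta)$.
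It follows that $(\pi,h)$ is regular on $\Theta\setminus\Theta_\beta$ whenever $h\perp\beta$.

The complement of a line in $Q$ contains a coset of a subgroup of finite index, and such a coset
has dense image in $A$. Hence each point of $\Theta$ lies outside $\Theta_\beta$ for two
nonproportional values of $\beta$. So $\pi$ is regular everywhere.

The sections of $\O_\Theta(\Theta)$ are the polar parts of the functions $D_V\log\theta$. Thus there
is a linear map $U:\h\to\C^g$ such that $(\pi,h)$ is the polar part of $D_{U(h)}\log\theta$. By
antisymmetry and translation, the same $U$ describes the pole of $n_{0,\alpha}$ along
$\Theta_\alpha$. Since $A$ is compact, we obtain
\[
n_{\beta,\beta+\alpha}(h)=D_{U(h)}\log(\tau_{\beta+\alpha}/\tau_\beta)+c_\alpha(h)
\qquad(h\perp\alpha),
\]
with constants $c_\alpha(h)$.

\smallskip\noindent(III) \textsl{Equation \eqref{N}.}
The constants $c_\alpha$ form a translation invariant closed system with values in $\C$. Let $B$ be
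a primitive with $B_0=0$. By uniqueness,
\[
B_{\beta+\gamma}-B_\beta=B_\gamma+t_\gamma\beta
\]
for some numbers $t_\gamma$. Symmetry gives $t_\gamma\beta=t_\beta\gamma$, so $t=0$ and $B$ is
additive. With $q(\beta,x)=q(\beta)+(B_\beta,x)$, the functions \eqref{ansatz} satisfy \eqref{M} and
\eqref{N}.

\smallskip\noindent(IV) \textsl{Equation \eqref{T}.}
At a general point of $\Theta$, put $\xi=u+\sum\tau_\alpha E_\alpha\in\g$, where
$(u,h)=\partial_h\tau_0$. All the $\tau_\alpha$ are nonzero there. By \eqref{omega}, equations
\eqref{M} and \eqref{N} with $\tau_0=0$ say that $\omega(\xi)$ has weight zero.

Since $[\xi,\xi]=0$, the element $\xi$ annihilates $\omega(\xi)$. Separating weights, we see that
every $E_\alpha$ annihilates $\omega(\xi)$. So $\omega(\xi)$ is $G$-invariant, and $\omega$ is constant
on the closure of the orbit of $\xi$. This closure contains an element $h\in\h$. Then
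$\omega(h)=\frac12h^2\in\Sym^2\h$ is $W$-invariant, which forces $h=0$. Hence $\omega(\xi)=0$.

By \eqref{omega}, this means that \eqref{T} holds on $\Theta$. The difference of the two sides of
\eqref{T} is therefore a section of $\O(2\Theta)$ divisible by $\theta$. So it equals
$c(h,k)\tau_0^2$ for a constant symmetric form $c$. Subtracting $\frac12c(x,x)$ from $q$ gives
\eqref{T}, and it does not affect \eqref{M} or \eqref{N}.
\end{proof}

\end{document}
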